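\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}
\def\cE{\mathcal E}\def\cC{\mathcal C}\def\cA{\mathcal A}
\def\e{\varepsilon}\def\be{\mathbf e}\def\one{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Ground states with continuous spins]{Non-existence of nontrivial ground states in planar disordered ferromagnets with continuous spins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{disordered ferromagnet, ground state, Liouville theorem, percolation, vortex, XY model}
\subjclass[2020]{82B44, 60K35, 58E20}

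\begin{abstract}
We consider the ferromagnet on $\Z^2$ with i.i.d.\ nonnegative couplings and spins in a compact connected manifold. We prove that almost surely every ground state is constant on each cluster of positive couplings. The only assumption is that the couplings are not deterministic. In particular, any amount of bond disorder destroys the vortex ground states of the XY model. The proof combines a logarithmic energy bound, coarse graining of boundary values, and an exchange between minimizers for different couplings.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Ground states of disordered ferromagnets}
A ground state of an infinite spin system is a configuration whose energy cannot be lowered by changing finitely many spins. In a ferromagnet the constant configurations are ground states. There may be others, in which a defect is held in place by the spins at infinity. A basic question about disordered systems is whether such states exist when the couplings are random.

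For the planar Ising model the defect is a domain wall, and the question is equivalent to Furstenberg's problem on bi-infinite geodesics in first-passage percolation \cite{Kes,New}. After partial results in \cite{LN,Wehr,DH,AH}, a recent preprint \cite{OAI} rules out bi-infinite geodesics for atomless weights under a moment condition. For such couplings the planar Ising ferromagnet has only its two constant ground states. In dimensions four and higher, nonconstant Ising ground states exist for suitable coupling laws \cite{BGP}.

This paper answers the planar question for continuous spins, such as those of the XY model. Here the defects are vortices, and with constant couplings vortex ground states do exist. Disorder has two opposing effects on them. Weak bonds attract a vortex and pin it locally. But an infinite sample contains ever more favorable locations, and a ground state has to be stable against moving the vortex to any of them. We show that the second effect always wins. The difficulty is that the behavior of a ground state at infinity is not prescribed. It may depend on the couplings, and it may involve infinitely many other vortices.

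\subsection{Main result}
The spin space $M$ is a compact connected smooth submanifold of $\R^m$, of positive dimension and without boundary. The nearest-neighbor edges $e$ of $\Z^2$ carry couplings $J_e\in[0,\infty)$. For a function $f$ on $\Z^2$ and an edge $e=\{x,y\}$ write $|\nabla_ef|=|f_x-f_y|$. The energy of $f$ on an edge set $F$ is
\begin{equation}\label{H}
H^J_F(f)=\sum_{e\in F}J_e\,|\nabla_ef|^2 .
\end{equation}
A configuration $\sigma:\Z^2\to M$ is a \emph{minimizer in} a finite set $\Lambda\subset\Z^2$ if $H^J_F(\sigma)\le H^J_F(\tau)$ for every $\tau:\Z^2\to M$ that agrees with $\sigma$ outside $\Lambda$. Here $F$ is any finite edge set that contains all edges meeting $\Lambda$. A \emph{ground state} is a minimizer in every finite set. It is \emph{trivial} if $\sigma_x=\sigma_y$ whenever $J_{\{x,y\}}>0$. When all couplings are positive, trivial means constant.

The unit circle gives the XY model, since then $|\sigma_x-\sigma_y|^2=2-2\cos(\theta_x-\theta_y)$. Spheres give the Heisenberg model and the other $O(m)$ models. The space of rank-one orthogonal projections of $\R^3$ gives the Lebwohl--Lasher model of a nematic liquid crystal.

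\begin{theorem}\label{th:main}
Let the couplings be i.i.d., with a law $\nu$ on $[0,\infty)$ that is not a point mass. Then almost surely every ground state is trivial.
\end{theorem}

The law $\nu$ may have atoms, including one at zero, and it need not have any finite moment. No symmetry of $M$ is assumed. The remaining laws are covered by the next statement, which shows that the hypothesis of Theorem \ref{th:main} is needed.

\begin{proposition}\label{pr:const}
If all couplings equal the same positive number, then nontrivial ground states exist if and only if $M$ is not simply connected.
\end{proposition}

\subsection{Related work}
Dario, Harel and Peled \cite{DHP} conjectured that in a translation-invariant planar system with Gaussian disorder, the observables coupled to the disorder are insensitive to distant boundary conditions, even to conditions that depend on the disorder. Theorem \ref{th:main} gives the zero-temperature form of this property for the ferromagnets \eqref{H}. Indeed, limits of minimizers in growing boxes are ground states. So almost surely, for each edge $e$, the supremum of $J_e|\nabla_e\sigma|^2$ over all minimizers in $[-N,N]^2$ tends to zero.

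In a homogeneous continuum medium, Sandier \cite{San} and Mironescu \cite{Mir} showed that the nonconstant entire minimizers of the planar Ginzburg--Landau energy are the radial vortices of degree $\pm1$. The energy of vortices in the homogeneous lattice XY model is analyzed in \cite{ADGP}. Vortices in periodic media are studied in \cite{ABCDP}, and rapidly oscillating random pinning terms in \cite{DRS}. The last three works concern scaling limits in bounded domains. We know of no earlier result that determines the infinite-volume ground states of the planar XY model with random positive couplings.

Several devices in our proof have antecedents. Sorting boundary data into classes and treating a whole class at once is the scheme by which bi-infinite geodesics were excluded in exponential last-passage percolation \cite{BHS,BBS}. Minimizers taken from separately raised environments are compared in \cite{OAI}. Those arguments depend on the planar ordering of geodesics. Continuous spins have no such order, and we use compactness in its place. The energy bound uses the averaged projections of Hardt, Kinderlehrer and Lin \cite{HKL,HL}. The oscillation bound is a lattice form of the Courant--Lebesgue argument combined with a maximum principle, as in the theory of harmonic maps \cite{Jost}. We prove the versions that we need.

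\subsection{Notation and conventions}
The Euclidean norm is $|\cdot|$, the maximum norm is $|\cdot|_\infty$, and $\be_1,\be_2$ are the coordinate vectors of $\Z^2$. Put $\Lambda_r(x)=\{y\in\Z^2:|y-x|_\infty\le r\}$. Let $\cE_r(x)$ be the set of edges with both endpoints in $\Lambda_r(x)$, and let
\[ A_r(x)=\cE_{2r}(x)\setminus\cE_r(x). \]
The center $x$ is omitted when it is the origin. For integers $r\ge1$ we have $|\Lambda_{2r}|\le25r^2$ and $|\cE_{2r}|\le 50r^2$. A circuit is a simple closed lattice path. The couplings $J+t\one_e$ are obtained by adding $t$ to $J_e$. We drop the superscript in \eqref{H} when the couplings are clear. The smallest point of the support of $\nu$ is denoted by $a$. All constants may depend on $M$ and $\nu$, and an unnumbered constant $C$ may differ between occurrences.

\section{Outline of the proof}\label{s:outline}

Edges with $J_e>a$ and edges with $J_e=a$ are treated separately. For the first kind we have a quantitative estimate. Let $e_0=\{0,\be_1\}$ and define
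\[
W_{N,\delta}=\bigl\{J_{e_0}\ge a+\delta,\text{ and some minimizer $\sigma$ in $\Lambda_N$ has }|\nabla_{e_0}\sigma|\ge\delta\bigr\}.
\]
The boundary values of $\sigma$ are arbitrary. The event is closed, by the compactness of $M$.

\begin{theorem}\label{th:above}
Assume $\nu((0,\infty))>1/2$. For all $\delta,\e>0$ there is $C(\delta,\e)<\infty$ such that $\P(W_{N,\delta})\le C(\delta,\e)N^{-2+\e}$ for all $N\ge1$.
\end{theorem}

The second statement matters only when $\nu$ has an atom at $a$.

\begin{theorem}\label{th:min}
Assume that $a>0$ and that $\nu$ is not a point mass. Almost surely, every ground state that satisfies $|\nabla_e\sigma|=0$ on all edges with $J_e>a$ is constant.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}, given Theorems \ref{th:above} and \ref{th:min}]
If $\nu((0,\infty))\le1/2$, all clusters of positive couplings are almost surely finite \cite{Har}. A ground state is constant on each of them, because making it constant there removes all the energy on the edges that meet the cluster.

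Let $\nu((0,\infty))>1/2$. A ground state is a minimizer in every box. Apply Theorem \ref{th:above} with $N\to\infty$, for each rational $\delta>0$ and, by lattice symmetry, at each edge. It follows that almost surely every ground state has $|\nabla_e\sigma|=0$ whenever $J_e>a$. If $a=0$ this is the assertion. If $a>0$, Theorem \ref{th:min} completes the proof.
\end{proof}

\begin{proof}[Idea of the proof of Theorem \ref{th:above}]
Call an edge active if, after its coupling is raised, some minimizer has a large gradient on it. Each active edge comes with its own couplings and its own minimizer. Well inside the box, each of these minimizers has energy $O(\log N)$. Hence many of them have bounded energy on one common annulus. There they are equicontinuous, so they fall into a bounded number of classes of nearly equal configurations.

Two minimizers of the same class can exchange their interiors at a small cost. The exchange moves each defect to an environment in which its edge has not been raised, and this saves a fixed amount of energy. So there are few active edges. Translation invariance turns this count into a probability bound.
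\end{proof}

\begin{proof}[Idea of the proof of Theorem \ref{th:min}]
Such a ground state solves the Euler--Lagrange equation for constant couplings. This makes its gradient vary slowly. The gradient also vanishes somewhere in every long run of edges, so it is small on most large circuits. The maximum principle then forces the state to be constant.
\end{proof}

Section \ref{s:reg} isolates the properties of the couplings that we use, and Section \ref{s:bounds} derives deterministic bounds for minimizers. Theorems \ref{th:above} and \ref{th:min} are proved in Sections \ref{s:above} and \ref{s:min}. Appendix \ref{a:maps} contains the geometric lemmas about $M$, and Appendix \ref{a:const} proves Proposition \ref{pr:const}.

\section{Regular couplings}\label{s:reg}

In Sections \ref{s:reg}--\ref{s:min} we assume $\nu((0,\infty))>1/2$. Fix $\alpha,b\in(0,\infty)$ with $\nu([\alpha,\infty))>1/2$ and $\nu([0,b])>1/2$. Given constants $c,D>0$, consider two conditions on $J$ at a center $x\in\Z^2$ and an integer scale $r\ge1$.
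\begin{itemize}
\item[(R1)] There is $\varphi:\Z^2\to[0,1]$ that equals $0$ on $\Lambda_r(x)$ and $1$ outside $\Lambda_{2r-1}(x)$, such that $H^J_{A_r(x)}(\varphi)\le D$ and $|\nabla_e\varphi|=0$ whenever $J_e>b$.
\item[(R2)] There are at least $cr$ edge-disjoint circuits in $\Lambda_{2r}(x)\setminus\Lambda_r(x)$ that surround $\Lambda_r(x)$ and use only edges with $J_e\ge\alpha$.
\end{itemize}
Say that $J$ is \emph{$(\rho,N)$-regular} if both conditions hold for all $x\in\Lambda_N$ and all integers $r\in[\rho,N]$.

\begin{lemma}\label{lm:reg}
There are $c,D,C\in(0,\infty)$ such that, for $1\le\rho\le N$,
\[ \P\bigl(J\text{ is not $(\rho,N)$-regular}\bigr)\le CN^5e^{-c\rho}. \]
\end{lemma}

\begin{proof}
We use Kesten's estimate \cite[Proposition 5.8]{Kes}. Let the edges of $\Z^2$ have i.i.d.\ nonnegative times that vanish with probability less than $1/2$. Then there are $c,C>0$ such that, for every $r$, the probability that some self-avoiding path from the origin has at least $r$ steps and total time less than $cr$ is at most $Ce^{-cr}$. It is enough to show that each condition fails at $(0,r)$ with probability at most $Cr^2e^{-cr}$.

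For (R1), give $e$ the time $\one\{J_e\le b\}$, and let $T(y)$ be the least time of a path from $\Lambda_r$ to $y$. Outside an event of the stated probability, $T(y)\ge cr$ whenever $|y|_\infty\ge2r$. Put $\varphi=\min\{1,T/(cr)\}$. Then $|\nabla_e\varphi|\le(cr)^{-1}\one\{J_e\le b\}$, so (R1) holds with $D=50b/c^2$.

For (R2), give the dual edge of $e$ the time $\one\{J_e\ge\alpha\}$. For a face $u$ of $\Z^2$, let $T^*(u)$ be the least time of a dual path to $u$ from the faces contained in $[-r-1,r+1]^2$. Outside an event of the stated probability, $T^*\ge cr$ on all faces not contained in $[-2r,2r]^2$. For each integer $0\le j<cr$, the faces with $T^*\le j$ then form a finite connected set. Its outer boundary is a circuit in $\Lambda_{2r}\setminus\Lambda_r$ around $\Lambda_r$. Each edge of this circuit separates a face with $T^*=j$ from a face with $T^*=j+1$. Hence its coupling is at least $\alpha$, and the circuits for different $j$ share no edge.
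\end{proof}

The constants $c$ and $D$ are now fixed.

\section{Bounds for oscillation and energy}\label{s:bounds}

This section is deterministic. Throughout, $\sigma$ is a minimizer in $\Lambda_N$ for couplings $J$. A vertex is \emph{anchored} if it lies outside $\Lambda_N$ or is joined to $\Z^2\setminus\Lambda_N$ by a path of positive couplings. We begin with a maximum principle. The constant $\eta_0$ comes from Lemma \ref{lm:retract}.

\begin{lemma}\label{lm:max}
Let $p\in M$ and $0<\eta\le\eta_0$. Let $\gamma$ be a circuit in $\Lambda_N$ on which $|\sigma-p|\le\eta$. Then $|\sigma_x-p|\le\eta$ at every anchored vertex $x$ inside $\gamma$.
\end{lemma}

\begin{proof}
Let $B=\{y\in M:|y-p|\le\eta\}$ and take the map $\Phi$ of Lemma \ref{lm:retract}. Replace $\sigma$ by $\Phi\circ\sigma$ inside $\gamma$. Since $\Phi$ is $1$-Lipschitz and fixes the spins on $\gamma$, no edge gains energy. Suppose $\sigma_x\notin B$. A path of positive couplings leads from $x$ to $\gamma$. Up to its first visit to $\gamma$, it contains an edge with one spin in $B$ and the other outside $B$. The energy of this edge strictly decreases, which contradicts minimality.
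\end{proof}

\begin{lemma}\label{lm:osc}
There is a constant $C_1$ with the following property. If {\rm(R2)} holds at $(x,r)$ and $\Lambda_{2r}(x)\subset\Lambda_N$, then
\[ |\sigma_y-\sigma_z|^2\le C_1H_{A_r(x)}(\sigma)\qquad\text{for all anchored }y,z\in\Lambda_r(x). \]
\end{lemma}

\begin{proof}
Write $Y=H_{A_r(x)}(\sigma)$. By the Cauchy--Schwarz inequality, the sum of $|\nabla_e\sigma|$ over all the circuits in (R2) is at most $(50r^2Y/\alpha)^{1/2}$. On one circuit the sum is therefore at most $V=c^{-1}(50Y/\alpha)^{1/2}$. If $V<\eta_0$, apply Lemma \ref{lm:max} with $p$ a spin on this circuit and $\eta\downarrow V$. This gives $|\sigma_y-\sigma_z|\le2V$. If $V\ge\eta_0$, then $|\sigma_y-\sigma_z|\le V\eta_0^{-1}\diam M$.
\end{proof}

Next we bound the energy $E(r)=H_{\cE_r}(\sigma)$.

\begin{lemma}\label{lm:step}
If $2\le r\le N/2$ and {\rm(R1)} holds at $(0,r)$, then
\begin{align}
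E(r)&\le Cr^2, \label{crude}\\
E(r)&\le C(\log r)\Bigl(1+\sqrt{E(2r)-E(r)}\,\Bigr). \label{step}
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi$ be given by (R1). Make $\sigma$ constant on the set $\{\varphi<1\}$, which contains $\Lambda_r$. The edges that leave this set lie in $\cE_{2r}$ and have couplings at most $b$. Minimality gives \eqref{crude}.

For \eqref{step}, put $Y=H_{A_r}(\sigma)=E(2r)-E(r)$ and $\ell=\lfloor\sqrt Y\rfloor+1$. For $0\le j<\ell$ define
\[ \varphi^j=\min\{1,\max\{0,\ell\varphi-j\}\},\qquad z^j=\varphi^j\sigma:\Z^2\to\R^m. \]
Let $F_j$ be the set of edges that meet $\{\varphi^j<1\}$. Then $\cE_r\subset F_j\subset\cE_{2r}$. Write an edge as $e=\{x,y\}$ with $\varphi_x\le\varphi_y$, so that $e\in F_j$ exactly when $\varphi^j_x<1$. With $\mu=\max_{p\in M}|p|$,
\[ |\nabla_ez^j|\le\varphi^j_x\,|\nabla_e\sigma|+\mu|\nabla_e\varphi^j|. \]
For $e\in F_j$ the first term vanishes unless $0<\varphi^j_x<1$. This occurs for at most one $j$, and only if $e\in A_r$. Also $\sum_j|\nabla_e\varphi^j|=\ell|\nabla_e\varphi|$. Therefore
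\[ \sum_{j=0}^{\ell-1}H_{F_j}(z^j)\le2Y+2\mu^2\ell^2D, \]
and some $j$ satisfies $H_{F_j}(z^j)\le C(1+\sqrt Y)$.

Apply Lemma \ref{lm:proj} to $z^j$ and $F_j$. We obtain $\tau:\Lambda_{2r}\to M$ that agrees with $\sigma$ where $\varphi^j=1$ and satisfies $H_{F_j}(\tau)\le C(\log r)H_{F_j}(z^j)$. Extend $\tau$ by $\sigma$. Minimality gives $E(r)\le H_{F_j}(\sigma)\le H_{F_j}(\tau)$.
\end{proof}

\begin{proposition}\label{pr:log}
For $0<\e\le1/2$ there are $K(\e)$ and $n_0(\e)$ with the following property. Let $n\ge n_0(\e)$ be an integer and let $N\ge2^{(1+\e)n+1}$. Assume that {\rm(R1)} holds at $(0,2^k)$ for all integers $k\in[n,(1+\e)n]$. Then $E(2^n)\le K(\e)n$.
\end{proposition}

\begin{proof}
Put $E_k=E(2^k)$ and $k_*=n+\lfloor\e n\rfloor$. By \eqref{step} there is $C_2\ge1$ such that
\[ E_k\le C_2n\bigl(1+\sqrt{E_{k+1}-E_k}\,\bigr)\qquad\text{for }n\le k\le k_*. \]
Let $K=16C_2^2/\e$ and suppose $E_n>Kn$. Then $E_k\ge2C_2n$ in this range, so $\sqrt{E_{k+1}-E_k}\ge E_k/(2C_2n)$. In terms of $u_k=E_k/(2C_2n)^2$,
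\[ u_{k+1}\ge u_k+u_k^2,\qquad u_n>\frac4{\e n}. \]
As long as $u_k\le1$ we have $1/u_{k+1}\le1/u_k-1/2$. Hence $u_k>1$ for some $k\le n+\e n/2+1$. The next term is at least $2$, and after that each term is at least the square of the previous one. Thus $\log_2u_{k_*}\ge2^{\e n/2-3}$. On the other hand \eqref{crude} gives $u_{k_*}\le C16^n$. These bounds are incompatible for large $n$.
\end{proof}

\section{No defect on an edge above the minimal coupling}\label{s:above}

Fix $\delta>0$ and $0<\e<1/10$. Constants in this section may depend on both. For large $N$ define the scales
\begin{equation}\label{scales}
n=\lfloor(1-\e)\log_2N\rfloor,\qquad\rho=2^{\lfloor\e n\rfloor},\qquad L=2^n/\rho.
\end{equation}
Then $N^{\e/2}\le\rho\le N^\e$, $L\ge\frac12N^{1-2\e}$ and $2^{(1+\e)n+1}\le N$.

Given $J$, call an edge $e$ \emph{active in} a box $\Lambda$ if there are $t\ge\delta/2$ and a minimizer $\sigma$ in $\Lambda$ for the couplings $J+t\one_e$ such that $|\nabla_e\sigma|\ge\delta$. The set of such $J$ is a countable union of closed sets. The main estimate is deterministic.

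\begin{proposition}\label{pr:count}
If $N$ is large and $J$ is $(\rho,N)$-regular, then at most $C\rho^2n$ edges of $\cE_L$ are active in $\Lambda_N$.
\end{proposition}

\begin{proof}
Let $\cA$ be the set of these edges. For each $e\in\cA$ fix $t_e$ and $\sigma^e$ as in the definition, and put $J^e=J+t_e\one_e$. Let $\cC$ be the set of vertices that are anchored for $J$.

\smallskip
\emph{Step 1: the effect of raising a coupling.}
Both endpoints of an edge $e=\{x,y\}\in\cA$ lie in $\cC$. To see this, suppose that the cluster of $x$ formed by the positive $J$-couplings is contained in $\Lambda_N$. Reset all spins of $\sigma^e$ on this cluster to $\sigma^e_y$. Every edge that meets the cluster now has zero $J^e$-energy, whereas $e$ had positive energy before. This contradicts minimality.

It follows that $\cC$ is also the anchored set for $J^e$. Raising a coupling preserves (R2). It also preserves (R1) at $(0,r)$ for $r\ge L$, because the cutoff function vanishes at both ends of $e$. So Proposition \ref{pr:log} gives, with $K=K(\e)$,
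\begin{equation}\label{total}
H^{J^e}_{\cE_{2^n}}(\sigma^e)\le Kn\qquad\text{for all }e\in\cA.
\end{equation}

\smallskip
\emph{Step 2: separating the defects.}
For distinct $e,f\in\cA$, say that $e$ \emph{blocks} $f$ if $|\nabla_f\sigma^e|>\delta/2$. Fix an endpoint $x_f$ of each $f$. If $e$ blocks $f$, Lemma \ref{lm:osc} shows that $\sigma^e$ has $J^e$-energy at least $\delta^2/(4C_1)$ on $A_\rho(x_f)$. These sets lie in $\cE_{2^n}$, and any one edge belongs to $A_\rho(x_f)$ for at most $100\rho^2$ edges $f$. By \eqref{total}, each $e$ blocks at most $\beta=400C_1K\delta^{-2}\rho^2n$ edges.

Join two elements of $\cA$ if one blocks the other. This graph has average degree at most $2\beta$. By Tur\'an's theorem it has an independent set $\cA'$ with $|\cA'|\ge|\cA|/(2\beta+1)$. For distinct $e,f\in\cA'$,
\begin{equation}\label{gain}
t_e\bigl(|\nabla_e\sigma^e|^2-|\nabla_e\sigma^f|^2\bigr)\ge\tfrac38\delta^3.
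\end{equation}

\smallskip
\emph{Step 3: a common annulus.}
There are at least $\e n/2$ powers of two $R$ with $2L\le R\le2^{n-2}$. Each edge lies in at most three of the corresponding sets $\cE_{4R}\setminus\cE_{R/2}$, and on these sets $J^e=J$. Average \eqref{total} over $R$ and over $e\in\cA'$, and apply Markov's inequality. We obtain one value of $R$ and a set $\cA''\subset\cA'$ with $|\cA''|\ge|\cA'|/2$ such that
\begin{equation}\label{ann}
H^J_{\cE_{4R}\setminus\cE_{R/2}}(\sigma^e)\le K_1:=12K/\e\qquad\text{for all }e\in\cA''.
\end{equation}
Put $S=\{x\in\Z^2:R\le|x|_\infty\le2R\}$. Every edge of $A_R$ has both endpoints in $S$.

\smallskip
\emph{Step 4: coarse graining.}
Let $0<\eta\le1/(12\kappa)$, with $\kappa$ from \eqref{normal}. Its value will be chosen in Step 5, independently of $N$. Take an integer $s\ge\max\{1,C_1K_1/\eta^2\}$ and put $r_0=2^{-s-3}R$. For large $N$ this is an integer and $r_0\ge\rho$.

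Let $x\in S$ and $e\in\cA''$. The sets $A_{2^ir_0}(x)$, $0\le i<s$, are disjoint and lie in $\cE_{4R}\setminus\cE_{R/2}$. By \eqref{ann}, $\sigma^e$ has energy at most $K_1/s$ on one of them. Lemma \ref{lm:osc} gives
\begin{equation}\label{equi}
|\sigma^e_y-\sigma^e_z|\le\eta\qquad\text{for }y,z\in\cC\cap\Lambda_{r_0}(x).
\end{equation}

Cover $S$ by at most $C4^s$ boxes $\Lambda_{r_0}(x)$ with $x\in S$. In each box that meets $\cC$, mark one vertex of $\cC$. Partition $M$ into finitely many cells of diameter at most $\eta$. The \emph{type} of $e\in\cA''$ is the list of the cells that contain the spins of $\sigma^e$ at the marked vertices. The number of types is bounded by a constant $T(\eta)$ that does not depend on $N$ or $J$. If $e$ and $f$ have the same type, \eqref{equi} gives
\begin{equation}\label{close}
|\sigma^e-\sigma^f|\le3\eta\qquad\text{on }\cC\cap S.
\end{equation}

\smallskip
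\emph{Step 5: the exchange.}
We show that for small $\eta$ no two edges of $\cA''$ have the same type. Suppose that $e\ne f$ do, and write $\sigma=\sigma^e$ and $\sigma'=\sigma^f$. Let $\varphi$ be the function in (R1) for $J$ at $(0,R)$. On $\cC$ define
\[ z=\varphi\sigma+(1-\varphi)\sigma',\qquad z'=\varphi\sigma'+(1-\varphi)\sigma. \]
By \eqref{close}, these functions stay within $3\eta$ of $M$. Let $\Pi$ be the nearest-point projection onto $M$. Put $\tau=\Pi z$ and $\tau'=\Pi z'$ on $\cC$, and put $\tau=\sigma$ and $\tau'=\sigma'$ off $\cC$. Then $(\tau,\tau')=(\sigma,\sigma')$ outside $\Lambda_{2R-1}$, and $(\tau,\tau')=(\sigma',\sigma)$ on $\cC\cap\Lambda_R$. No edge with a positive coupling in $J$, $J^e$ or $J^f$ joins $\cC$ to its complement.

Let $g\in A_R$ have both endpoints in $\cC$. We have $z+z'=\sigma+\sigma'$ and $z-z'=(2\varphi-1)(\sigma-\sigma')$. By \eqref{close},
\[
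|\nabla_g(z-z')|^2\le\bigl(|\nabla_g(\sigma-\sigma')|+6\eta|\nabla_g\varphi|\bigr)^2
\le(1+\eta)|\nabla_g(\sigma-\sigma')|^2+72\eta|\nabla_g\varphi|^2.
\]
The parallelogram identity and the Lipschitz bound \eqref{Pi} now give
\[
|\nabla_g\tau|^2+|\nabla_g\tau'|^2\le
\frac{(1+\eta)\bigl(|\nabla_g\sigma|^2+|\nabla_g\sigma'|^2\bigr)+36\eta|\nabla_g\varphi|^2}{(1-6\kappa\eta)^2}.
\]
Multiply by $J_g$ and sum. By \eqref{ann} and (R1),
\begin{equation}\label{cost}
H^J_{A_R}(\tau)+H^J_{A_R}(\tau')-H^J_{A_R}(\sigma)-H^J_{A_R}(\sigma')\le C_3\eta(K_1+D),
\end{equation}
where $C_3$ depends only on $\kappa$.

On $\cE_R$ the sum of the two $J$-energies is unchanged. The edges $e$ and $f$ lie in $\cC\cap\Lambda_R$, where the two configurations were exchanged. Add the minimality inequalities of $\sigma$ for $J^e$ and of $\sigma'$ for $J^f$. With \eqref{cost} and \eqref{gain} we get
\begin{align*}
0&\le\bigl[H^{J^e}_{\cE_{2R}}(\tau)-H^{J^e}_{\cE_{2R}}(\sigma)\bigr]+\bigl[H^{J^f}_{\cE_{2R}}(\tau')-H^{J^f}_{\cE_{2R}}(\sigma')\bigr]\\
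&\le C_3\eta(K_1+D)+t_e\bigl(|\nabla_e\sigma'|^2-|\nabla_e\sigma|^2\bigr)+t_f\bigl(|\nabla_f\sigma|^2-|\nabla_f\sigma'|^2\bigr)\\
&\le C_3\eta(K_1+D)-\tfrac34\delta^3.
\end{align*}
The constants $C_3$, $K_1$ and $D$ do not depend on $\eta$. Choosing $\eta$ so that the last line is negative gives a contradiction.

Hence $|\cA''|\le T(\eta)$, and $|\cA|\le2T(\eta)(2\beta+1)\le C\rho^2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:above}]
Let $q_N$ be the probability that $e_0$ is active in $\Lambda_N$. It is nonincreasing in $N$. If an edge $\{x,x+\be_1\}\in\cE_L$ is active in $\Lambda_{2N}(x)$, then it is active in the smaller box $\Lambda_N$. There are at least $L^2$ horizontal edges in $\cE_L$. Translation invariance, Proposition \ref{pr:count} and Lemma \ref{lm:reg} give, for large $N$,
\begin{equation}\label{qN}
q_{2N}\le\frac{C\rho^2n}{L^2}+CN^5e^{-c\rho}\le CN^{-2+7\e}.
\end{equation}

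Let $J'$ be obtained from $J$ by resampling $J_{e_0}$ independently. Suppose that $J\in W_{N,\delta}$ and $J'_{e_0}\le a+\delta/2$. Then $J=J'+t\one_{e_0}$ with $t\ge\delta/2$, so $e_0$ is active in $\Lambda_N$ for $J'$. Since $J'$ has the law of $J$,
\[ \P(W_{N,\delta})\,\nu\bigl([a,a+\delta/2]\bigr)\le q_N. \]
The second factor is positive by the definition of $a$. As $\e$ can be taken arbitrarily small, \eqref{qN} proves the theorem.
\end{proof}

\begin{remark}
The order $N^{-2}$ is what a single defect at a uniformly random position in $\Lambda_N$ would give. Theorem \ref{th:above} says that optimizing over all boundary conditions exceeds this order by at most a factor $N^{o(1)}$. We do not prove a matching lower bound.
\end{remark}

\section{No defect confined to the edges of minimal coupling}\label{s:min}

Let $\Delta f(x)=\sum_{y\sim x}(f_y-f_x)$ and $\partial_i^2f(x)=f_{x+\be_i}-2f_x+f_{x-\be_i}$. We use the potential kernel $G$ of $\Z^2$, normalized by $\Delta G=\one_{\{0\}}$. It satisfies $G(x)=\frac1{2\pi}\log|x|+\mathrm{const}+O(|x|^{-2})$ \cite[Theorem 4.4.4]{LL}. Consequently
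\begin{equation}\label{G}
|\partial_i^2G(x)|\le C(1+|x|)^{-2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:min}]
By Lemma \ref{lm:reg}, the inequality $\nu(\{a\})<1$ and the Borel--Cantelli lemma, the following hold almost surely for all large $n$.
\begin{itemize}
\item[(i)] $J$ is $(2^n,4^n)$-regular.
\item[(ii)] Every horizontal or vertical run of $n^2$ consecutive edges in $\Lambda_{2^n}$ contains an edge with $J_e>a$.
\end{itemize}
Fix such $J$ with all $J_e\ge a$, and let $\sigma$ be a ground state as in the theorem. Put $r=2^n$ with $n$ large. By (i), Proposition \ref{pr:log} with $\e=1/2$, and $a>0$,
\begin{equation}\label{Dir}
\sum_{e\in\cE_{2r}}|\nabla_e\sigma|^2\le Cn.
\end{equation}

Minimality at the single vertex $x$ shows that $\sum_{y\sim x}J_{\{x,y\}}(\sigma_y-\sigma_x)$ is normal to $M$ at $\sigma_x$. By the hypothesis on $\sigma$, this vector equals $a\Delta\sigma(x)$. So \eqref{normal} gives
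\begin{equation}\label{EL}
|\Delta\sigma(x)|\le\kappa\sum_{y\sim x}|\sigma_y-\sigma_x|^2.
\end{equation}

Take $\chi:\Z^2\to[0,1]$ that equals $1$ on $\Lambda_r$ and $0$ outside $\Lambda_{3r/2}$, with $|\nabla_e\chi|\le C/r$ and $|\Delta\chi|\le C/r^2$. The function $f=\chi\sigma$ satisfies
\[ \Delta f(x)=\chi_x\Delta\sigma(x)+\sum_{y\sim x}(\chi_y-\chi_x)(\sigma_y-\sigma_x)+\sigma_x\Delta\chi(x). \]
By \eqref{Dir}, \eqref{EL} and the Cauchy--Schwarz inequality, $\sum_x|\Delta f(x)|\le Cn$. Since $f$ has finite support, $f=G*\Delta f$. Then \eqref{G} yields
\[ \sum_{x\in\Lambda_r}|\partial_i^2f(x)|\le Cn^2,\qquad i=1,2. \]

Let $e\in\cE_r$ be parallel to $\be_i$. By (ii), there is an edge of $\cE_r$ on the same line and within distance $n^2$ along which $\sigma$ does not change. As $f=\sigma$ on $\Lambda_r$, the quantity $|\nabla_e\sigma|$ is at most the sum of $|\partial_i^2f|$ over the vertices between the two edges. Each vertex is used for $O(n^2)$ edges $e$. Hence
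\[ \sum_{e\in\cE_r}|\nabla_e\sigma|\le Cn^4. \]
On one of the circuits $\{|x|_\infty=k\}$, $r/2<k\le r$, the sum of $|\nabla_e\sigma|$ is therefore at most $Cn^42^{-n}$. All vertices are anchored. By Lemma \ref{lm:max}, the oscillation of $\sigma$ on $\Lambda_{r/2}$ is at most $Cn^42^{-n}$. Let $n\to\infty$.
\end{proof}

\appendix

\section{Maps into the spin space}\label{a:maps}

Since $M$ is compact and smooth, there is $\kappa\ge1$ such that
\begin{equation}\label{normal}
\text{the component of $y-w$ normal to $M$ at $w$ has length at most $\kappa|y-w|^2$}
\end{equation}
for all $y,w\in M$. Let $z,z'\in\R^m$ be within distance $s\le1/(4\kappa)$ of $M$, and let $w,w'$ be nearest points of $M$ to them. The vectors $z-w$ and $z'-w'$ are normal at $w$ and $w'$. So \eqref{normal} gives $\langle z-z',w-w'\rangle\ge(1-2\kappa s)|w-w'|^2$. Thus the nearest point $\Pi z$ is unique, and
\begin{equation}\label{Pi}
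|\Pi z-\Pi z'|\le\frac{|z-z'|}{1-2\kappa s}\le2|z-z'|.
\end{equation}

\begin{lemma}\label{lm:retract}
Let $p\in M$, $0<\eta\le\eta_0:=1/(120\kappa)$ and $B=\{y\in M:|y-p|\le\eta\}$. There is $\Phi:M\to M$ that fixes every point of $B$ and satisfies $|\Phi(y)-\Phi(z)|\le|y-z|$ for all $y,z\in M$. The inequality is strict if $y\in B$ and $z\notin B$.
\end{lemma}

\begin{proof}
Let $z\in M$ with $|z-p|\le60\eta$. Let $w$ be a nearest point of $B$ to $z$, and put $s=|z-w|\le60\eta$. We claim that
\begin{equation}\label{vi}
\langle z-w,y-w\rangle\le-\frac s{8\eta}|y-w|^2\qquad\text{for all }y\in B.
\end{equation}
We may assume $s>0$. Let $u$ and $v$ be the tangential parts of $z-w$ and $w-p$ at $w$. By \eqref{normal}, $|u|\ge s-\kappa s^2\ge s/2$. Since $u\ne0$, we must have $|w-p|=\eta$, and then $0<|v|\le\eta$ by \eqref{normal}. The Lagrange condition gives $u=\lambda v$ with $\lambda\ge0$, so $\lambda\ge s/(2\eta)$. Hence $z-w=\lambda(w-p)+\zeta$, where $\zeta$ is normal at $w$ and
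\[ |\zeta|\le\kappa s^2+\lambda\kappa\eta^2\le121\kappa\lambda\eta^2. \]
From $|y-p|\le|w-p|$ we get $\langle w-p,y-w\rangle\le-\frac12|y-w|^2$. Another use of \eqref{normal} gives
\[ \langle z-w,y-w\rangle\le\lambda\bigl(-\tfrac12+121\kappa^2\eta^2\bigr)|y-w|^2\le-\tfrac14\lambda|y-w|^2, \]
which proves \eqref{vi}.

Write $w=\pi(z)$. Add \eqref{vi} for two points $z,z'$ at distances $s,s'$ from $B$, taking $y=\pi(z')$ and $y=\pi(z)$ respectively. This shows that $\pi$ is single-valued and that
\begin{equation}\label{pilip}
\Bigl(1+\frac{s+s'}{8\eta}\Bigr)|\pi(z)-\pi(z')|\le|z-z'|.
\end{equation}

Let $\psi(z)$ equal $1$ for $|z-p|\le25\eta$, equal $0$ for $|z-p|\ge50\eta$, and be affine in $|z-p|$ in between. Define
\[ \Phi(z)=\Pi\bigl(p+\psi(z)(\pi(z)-p)\bigr), \]
with $\Phi(z)=p$ when $\psi(z)=0$. This map fixes $B$. By \eqref{Pi}, $|\Phi-p|\le2\eta$. So the desired inequality holds strictly when $|y-z|>4\eta$.

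Let $|y-z|\le4\eta$. If both points are within $25\eta$ of $p$, then $\Phi=\pi$ at both, and \eqref{pilip} gives the inequality and its strict form. This covers the case $y\in B$. If one point is farther than $60\eta$ from $p$, then $\Phi=p$ at both. In the remaining case both points are at distance at least $20\eta$ from $B$. Then \eqref{Pi} and \eqref{pilip} give $|\Phi(y)-\Phi(z)|\le2(\frac16+\frac1{25})|y-z|$.
\end{proof}

The next lemma is a lattice version of the averaging method of \cite{HKL,HL}. The logarithm arises because $M$ need not be simply connected.

\begin{lemma}\label{lm:proj}
There is $C$, depending only on $M$, with the following property. Let $r\ge2$ be an integer, $F\subset\cE_{2r}$ and $z:\Lambda_{2r}\to\R^m$, and let $J$ be any nonnegative couplings. Then there is $\tau:\Lambda_{2r}\to M$ such that $\tau_x=z_x$ whenever $z_x\in M$, and
\[ H^J_F(\tau)\le C(\log r)H^J_F(z). \]
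\end{lemma}

\begin{proof}
Note that $m\ge2$. For $y\in\R^m$ let $k_i$ be a point of $\Z+\frac12$ nearest to $y_i$. Let $d(y)$ be the second smallest of the $m$ numbers $|y_i-k_i|$. The function $d$ is $1$-Lipschitz and at most $1/2$. Where $d(y)>0$ define
\[ P(y)_i=k_i+\tfrac12\max\Bigl\{-1,\min\Bigl\{1,\frac{y_i-k_i}{d(y)}\Bigr\}\Bigr\},\qquad1\le i\le m. \]
If $y_i$ is an integer, both choices of $k_i$ give $P(y)_i=y_i$. The map $P$ is locally Lipschitz, with local constant at most $C/d$, and $|P(y)-y|\le\sqrt m$. At most one coordinate of $P(y)$ is not an integer. So $P(y)$ lies on an edge of the grid $\Z^m$.

Fix a small $h>0$. For $\xi\in[0,1]^m$ put $d_\xi(y)=d(y/h-\xi)$ and $P_\xi(y)=h(P(y/h-\xi)+\xi)$. Define a map $g_\xi$ from the union of the edges of the grid $h(\Z^m+\xi)$ into $M$ as follows. Send each vertex to a nearest point of $M$. Send each edge, at constant speed, to a shortest path in $M$ between the images of its endpoints. Since $M$ is compact and connected, its intrinsic distance is at most a constant times the Euclidean distance. Hence $g_\xi$ is $C/h$-Lipschitz along the edges, and
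\[ |g_\xi(P_\xi(y))-y|\le C'h\qquad\text{whenever }\dist(y,M)\le h, \]
with $C'$ independent of $h$ and $\xi$. Fix $h$ so that $C'h\le1/(4\kappa)$. With $\omega(y)=\min\{1,\dist(y,M)/h\}$, define on $\{d_\xi>0\}$
\[ Q_\xi(y)=\Pi\bigl(\omega(y)\,g_\xi(P_\xi(y))+(1-\omega(y))\,y\bigr). \]
The argument of $\Pi$ is within $1/(4\kappa)$ of $M$. The map $Q_\xi$ fixes the points of $M$ in its domain, and its local Lipschitz constant is at most $C/d_\xi$. It follows that, for all $y,y'$ in the domain,
\begin{equation}\label{Q}
|Q_\xi(y)-Q_\xi(y')|\le\frac{C|y-y'|}{d_\xi(y)}.
\end{equation}
Indeed, if $|y-y'|\le hd_\xi(y)/2$, then $d_\xi\ge d_\xi(y)/2$ on the segment from $y$ to $y'$. Otherwise we bound the left side by $\diam M$.

Now let $\xi$ be uniformly distributed. For fixed $y$, the variable $d_\xi(y)$ is the second smallest of $m$ independent uniform variables on $[0,\frac12]$. So $\P(d_\xi(y)\le s)\le2m^2s^2$. Let $\Omega$ be the event that $d_\xi(z_x)\ge1/(10mr)$ for all $x\in\Lambda_{2r}$. A union bound gives $\P(\Omega)\ge1/2$. Summing over dyadic ranges of $d_\xi(z_x)$ gives $\E[d_\xi(z_x)^{-2};\Omega]\le C\log r$ for each $x$. By \eqref{Q},
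\[ \E\bigl[H^J_F(Q_\xi\circ z)\bigm|\Omega\bigr]\le C(\log r)H^J_F(z). \]
Take $\tau=Q_\xi\circ z$ for a suitable $\xi\in\Omega$.
\end{proof}

\begin{lemma}\label{lm:proj2}
If $M$ is simply connected, Lemma \ref{lm:proj} holds without the factor $\log r$.
\end{lemma}

\begin{proof}
Now $m\ge3$. Repeat the previous proof with $d(y)$ equal to the third smallest of the numbers $|y_i-k_i|$. Then $P$ takes values in the two-dimensional faces of the grid, and we have to extend $g_\xi$ over these faces.

On a face within distance $(\sqrt m+1)h$ of $M$, the boundary loop has length $O(h)$. For small $h$, fill it by coning to one of its points and applying $\Pi$. On the other faces, the boundary loops have a common Lipschitz bound. By the Arzel\`a--Ascoli theorem, each is uniformly within $1/(4\kappa)$ of one of finitely many Lipschitz loops. Each of these has a Lipschitz filling, since $M$ is simply connected. Join the given loop to the nearby one by applying $\Pi$ to the linear homotopy. This extends $g_\xi$ with a Lipschitz bound that is uniform in the face and in $\xi$.

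Inequality \eqref{Q} follows as before. Now $\P(d_\xi(y)\le s)\le Cs^3$, so $\E[d_\xi(y)^{-2}]\le C$.
\end{proof}

\section{Constant couplings}\label{a:const}

\begin{proof}[Proof of Proposition \ref{pr:const}]
We may take $J\equiv1$. Then (R1) and (R2) hold at all centers and scales, with $\alpha=b=c=1$ and $D=50$.

Let $M$ be simply connected and let $\sigma$ be a ground state. Put $E_k=E(2^k)$. Using Lemma \ref{lm:proj2} in the proof of \eqref{step} gives $E_k\le C(1+\sqrt{E_{k+1}-E_k})$ for $k\ge1$, with $C\ge1$. If some $E_k\ge8C^2$, then from that index on $u_k=E_k/(4C^2)$ satisfies $u_k\ge2$ and $u_{k+1}\ge u_k^2$. This contradicts \eqref{crude}. So the total energy is finite, and $H_{A_r}(\sigma)\to0$ as $r\to\infty$. By Lemma \ref{lm:osc}, $\sigma$ is constant.

Now let $\gamma:S^1\to M$ be a smooth loop that is not contractible. For a large integer $L$ put $S=\{x\in\Z^2:L\le|x|_\infty\le2L\}$, and write $\gamma_x=\gamma(x/|x|)$. The functional
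\[ \mathcal F(\sigma)=\sum_e|\nabla_e\sigma|^2+L^{-1/2}\sum_{x\in S}|\sigma_x-\gamma_x|^2 \]
is lower semicontinuous on the compact space $M^{\Z^2}$. Let $\sigma^L$ minimize it.

Fix $p\in M$. Take $\chi:\Z^2\to[0,1]$ that equals $1$ on $S$, vanishes for $|x|_\infty\le L/2$ and for $|x|_\infty\ge3L$, and has $|\nabla_e\chi|\le C/L$. The function $z_x=p+\chi_x(\gamma_x-p)$ has total energy at most $C$. Apply Lemma \ref{lm:proj} with $r=2L$ and extend the result by $p$. This shows that $\mathcal F(\sigma^L)\le C\log L$. Hence on one of the circuits $\{|x|_\infty=k\}$, $L\le k\le2L$, we have $|\sigma^L_x-\gamma_x|^2\le CL^{-1/2}\log L$ at every vertex.

Let $\delta_0>0$ be small, depending only on $\kappa$, and suppose that $|\nabla_e\sigma^L|\le\delta_0$ for all $e$. Interpolate $\sigma^L$ bilinearly and apply $\Pi$. This gives a continuous map $\R^2\to M$. For large $L$ its restriction to the above circuit is within $1/(4\kappa)$ of $x\mapsto\gamma(x/|x|)$. The two loops are then homotopic, so $\gamma$ is contractible, a contradiction.

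Thus for each large $L$ some edge has $|\nabla_e\sigma^L|>\delta_0$. Translate an endpoint of this edge to the origin and take a subsequential limit. The limit is not constant. Changing the spins in a fixed finite set alters the second term of $\mathcal F$ by $O(L^{-1/2})$, so the limit is a ground state.
\end{proof}

\end{document}
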